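\documentclass[leqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\un}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\wh}{\widehat}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\DeclareMathOperator*{\Sup}{sup^{+}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Multi-frequency maximal inequalities]{Multi-frequency maximal inequalities on noncommutative $L_2$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

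\thanks{{\it Mathematics Subject Classification:} Primary: 42B25, 46L52. Secondary: 42B15, 46L51, 46L55}
\thanks{{\it Key words:} Bourgain's logarithmic lemma, noncommutative maximal inequalities, Fourier multipliers, transference, Rademacher--Menshov inequality, quantum tori}

\begin{abstract}
We study the maximal operator of the Fourier projections onto the dyadic neighborhoods of $K$ arbitrary frequencies. We prove that its $L_2$-norm is $O(\log K)$ for functions with values in any semifinite noncommutative $L_2$-space. This is the operator-valued form of Bourgain's logarithmic lemma, whose absence was recently pointed out by Hong, Li, Ricard and Wang. The result also improves the commutative one, where Bourgain's bound is $(\log K)^2$. For separated frequencies we obtain an $m$-parameter inequality with constant $O((\log K)^m)$; the known two-parameter inequality requires rational frequencies. We show that both orders of growth are optimal. Finally, we transfer the inequalities to trace preserving flows and quantum tori, and the one-parameter inequality to $\Z^d$.
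\end{abstract}

\maketitle

\section{Introduction}

Let $\La\subset\R$ be a set of at most $K$ points, $K\ge2$, and let $R_j$ be its closed neighborhood of radius $2^{-j}$. Bourgain \cite[Lemma~4.1]{B89} proved that
\begin{equation}\label{Bourgain}
 \Big\|\sup_j\big|\mathcal F^{-1}(\un_{R_j}\wh f\,)\big|\Big\|_2\le C(\log K)^2\|f\|_2 ,\qquad f\in L_2(\R).
\end{equation}
This inequality was the main analytic tool in his pointwise ergodic theorem along polynomials. It later became a standard ingredient of time-frequency analysis; see \cite{La, DTT, NOT}.

Three questions about \eqref{Bourgain} have, to our knowledge, remained open. The first is whether it holds for operator-valued functions. Noncommutative maximal inequalities are now available for martingales, ergodic averages and many Fourier summation methods \cite{Ju, JX, Mei, CXY, HWW}. However, in their recent work on polynomial ergodic averages, Hong, Li, Ricard and Wang \cite[Section~6]{HLRW} note that no suitable noncommutative counterpart of \eqref{Bourgain} is available, and they have to argue without it. The second question is the correct growth in $K$. Bourgain, Kostyukovsky and Olevskii \cite{BKO} showed that some power of $\log K$ is necessary, and we know of no upper bound better than \eqref{Bourgain} for general $\La$. The third concerns several independent scales. Krause, Mirek and Trojan \cite{KMT} obtained a two-parameter inequality for rational frequencies, with a constant depending on their denominators. We answer all three questions.

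\medskip

The three difficulties have a common source. Bourgain's proof fixes a point $s$, regards the $K$ frequency components at $s$ as a path in $\ell_2^K$ indexed by $j$, and bounds the metric entropy of this path by L\'epingle's inequality. A chaining argument is then carried out at each point separately. This procedure has no evident meaning for operators, and it uses the linear order of the scales.

We work instead with Fourier multipliers, as do Xiong, Xu and Yin \cite{XXY}. They develop function spaces on quantum tori without pointwise maximal functions, by proving the required estimates for Fourier multipliers. They also use the transference of \cite{CXY}, in which a torus acts by multipliers and the orbit of an element is treated as a Banach space valued function. A similar action appears in our proof. Our torus is $\T^\La$; it acts by rotating independently the $K$ spectral pieces of $f$. Translations of $f$ trace a linear orbit in $\T^\La$. The volume of a neighborhood of a segment of this orbit can double only $O(K\log K)$ times as the segment grows. Between two doublings the $K$ frequencies can be treated as a single one, with no loss in the constant. The few remaining scales are handled by orthogonality.

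\medskip

We need some notation to state the results. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace, and $\N=L_\infty(\R^d)\overline\otimes\M$. For a bounded function $\phi$ on $\R^d$, let $M_\phi$ be the Fourier multiplier with symbol $\phi$ on $L_2(\N)=L_2(\R^d;L_2(\M))$; we write $M_R$ if $\phi=\un_R$. Fix a decomposition $\R^d=\R^{d_1}\times\cdots\times\R^{d_m}$ and a set $\La\subset\R^d$ of at most $K$ points, $K\ge2$. For $n\in\Z^m$ put
$$Q_n=\{\xi\in\R^d: |\xi_i|\le 2^{-n_i},\ 1\le i\le m\},\qquad R_n=\La+Q_n .$$
We call $\La$ \emph{separated} if the sets $\la+Q_0$, $\la\in\La$, are pairwise disjoint. The symbol $\|\sup^+_nx_n\|_2$ denotes the noncommutative maximal norm, recalled in section~\ref{prelim}. Our results fall into four groups.

\medskip\noindent{\bf One parameter.} Let $m=1$. For every $\La$, separated or not,
$$\big\|\Sup_{j\in\Z}M_{R_j}f\big\|_2\les \log K\,\|f\|_2,\qquad f\in L_2(\N)$$
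(Theorem~\ref{one}). For $\M=\C$ this removes one logarithm from \eqref{Bourgain}.

\medskip\noindent{\bf Several parameters.} If $\La$ is separated, then
$$\big\|\Sup_{n\in\mathbb N_0^m}M_{R_n}f\big\|_2\les (\log K)^m\,\|f\|_2,\qquad f\in L_2(\N)$$
(Theorem~\ref{several}). No arithmetic assumption is made on $\La$.

\medskip\noindent{\bf Optimality.} The orders $\log K$ and $(\log K)^m$ are attained by scalar functions (Theorem~\ref{sharp}). Without separation, the two-parameter constant grows at least like $K^{1/4}$ (Remark~\ref{unsep}).

\medskip\noindent{\bf Transference.} Both inequalities hold for the spectral projections of any trace preserving action of $\R^d$, in particular on quantum tori. The one-parameter inequality also holds on $\Z^d$ (section~\ref{link}).

\medskip

Several ingredients come from earlier work. For rational frequencies, Mirek and Trojan \cite{MT} and then \cite{KMT} treat the small scales by the Rademacher--Menshov argument and the large ones by periodicity. Our stable intervals replace periodicity. The pigeonholing of volumes is in the spirit of Bourgain's regular Bohr sets \cite{B99}, and the averaging over translations is that of Calder\'on \cite{Ca}. Noncommutative Rademacher--Menshov inequalities go back to Defant and Junge \cite{DJ}. The example behind the lower bound, an ordering of $\Z^2$ by angle, comes from Kim \cite{Ki} and Karagulyan \cite{Ka}. The new point is Theorem~\ref{block}, together with the counting in Lemma~\ref{count}.

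Throughout, $e(t)=e^{2\pi{\rm i}t}$ and $e_\la(s)=e(\la\cdot s)$. We write $A\les B$ if $A\le CB$ with $C$ depending only on $d$; such constants never depend on $\M$, $\La$ or $K$.

\section{Preliminaries}\label{prelim}

This section records the properties of the maximal norm that we use, and two standard facts on Fourier multipliers.

\subsection{Noncommutative maximal norms}

For a finite family $(x_n)_{n\in E}$ in $L_2(\M)$ set
$$\big\|\Sup_{n\in E}x_n\big\|_2=\inf\big\{\|a\|_2: a\in L_2(\M)_+,\ \re(\omega x_n)\le a\ \text{ for all } n\in E,\ |\omega|=1\big\}.$$
If $\M$ is commutative, this is $\|\max_n|x_n|\|_2$. For a selfadjoint family, the norm of the space $L_2(\M;\ell_\infty)$ of Pisier and Junge \cite{Pi, Ju} is the infimum of $\|a\|_2$ over all $a$ with $-a\le x_n\le a$. Passing to real and imaginary parts, we see that the two norms agree up to a factor $2$. The maximal norm of an infinite family is the supremum over its finite subfamilies (see \cite[Section~2]{JX}). So it suffices to consider finite index sets in all proofs.

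\begin{lem}\label{norm}
\begin{enumerate}[\rm(i)]
\item The above expression is a norm on $L_2(\M)^E$. For a constant family $x_n=x$ it is at most $\|x\|_2$.
\item If $E=\bigcup_\beta E_\beta$, then
$\big\|\Sup_{n\in E}x_n\big\|_2^2\le\sum_\beta\big\|\Sup_{n\in E_\beta}x_n\big\|_2^2.$
\item If $\Omega$ is a $\sigma$-finite measure space and $f_n\in L_2(\Omega;L_2(\M))$, then
$$\big\|\Sup_{n\in E}f_n\big\|_{L_2(L_\infty(\Omega)\overline\otimes\M)}^2=\int_\Omega\big\|\Sup_{n\in E}f_n(s)\big\|_{L_2(\M)}^2\,ds.$$
\end{enumerate}
\end{lem}

\begin{proof}
The norm axioms are immediate. Since $(\re(\omega x))^2\le\frac12(x^*x+xx^*)$, the square root of the right-hand side is a majorant of $x$, and its norm is $\|x\|_2$. This proves (i). If $a_\beta$ is a majorant on $E_\beta$, then $(\sum_\beta a_\beta^2)^{1/2}$ is a majorant on $E$, whence (ii).

A majorant of $(f_n)$ gives a majorant of $(f_n(s))$ for almost every $s$, so the inequality $\ge$ holds in (iii). For simple functions the converse follows by choosing a majorant on each set of constancy. By (i) and (ii), both sides are continuous in the $f_n$, so equality holds in general.
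\end{proof}

\subsection{Fourier multipliers}

We regard each $\R^{d_i}$ as a subspace of $\R^d$, and write $\R^I=\prod_{i\in I}\R^{d_i}$ for $I\subset\{1,\dots,m\}$. Let $\gamma^i_j$ be the uniform probability measure on the ball $\{s\in\R^{d_i}:|s|\le2^j\}$. For $n\in\Z^I$, let $\gamma_n$ be the convolution of the $\gamma^i_{n_i}$, $i\in I$.

The only maximal theorem we take from the literature is Mei's \cite{Mei} (see also \cite[Section~4]{CXY}): all averages over centered balls of a positive $g\in L_2(\R^k;L_2(\M))$ are majorized by a single $a$ with $\|a\|_2\le C_k\|g\|_2$. Averages preserve order, so this can be applied in each group of variables in turn. Splitting $g$ into four positive parts, we get the following.

\begin{lem}\label{HL}
For $g$ in $L_2(\R^I;L_2(\M))$ or in $L_2(\N)$, we have
$\big\|\Sup_{n\in\Z^I}\gamma_n*g\big\|_2\les\|g\|_2.$
\end{lem}

The bounds $|1-\wh{\gamma^i_0}(\eta)|\les|\eta_i|$ and $|\wh{\gamma^i_0}(\eta)|\les|\eta_i|^{-1}$ give
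\begin{equation}\label{square}
 \sum_{j\in\Z}\big|\un_{\{|\eta_i|\le2^{-j}\}}-\wh{\gamma^i_j}(\eta)\big|^2\les1,\qquad \eta\in\R^d.
\end{equation}

All intervals of indices below are intervals of integers. A family of symbols $(\sigma_j)_{j\in E}$ is called \emph{elementary} if the interval $E$ can be partitioned into intervals $E_\beta$ such that $\sigma_j$ equals a fixed symbol $\sigma_{(\beta)}$ on $E_\beta$, and $\sum_\beta|\sigma_{(\beta)}|^2\les1$ pointwise. In this case Lemma~\ref{norm} and the Plancherel formula yield
\begin{equation}\label{elem}
 \big\|\Sup_{j\in E}M_{\sigma_j}f\big\|_2\les\|f\|_2 .
\end{equation}
The next lemma is the Rademacher--Menshov argument, written at the level of symbols.

\begin{lem}\label{RM}
Let $(S_j)$ be a decreasing sequence of measurable subsets of $\R^d$. Let $b_0<\cdots<b_L$ and $D_l=S_{b_l}\setminus S_{b_{l+1}}$. There are at most $2+\log_2L$ elementary families $\sigma^p$ on $[b_0,b_L)$ such that
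$$\un_{S_j}=\sum_p\sigma^p_j+\un_{S_j}\un_{D_l},\qquad b_l\le j<b_{l+1}.$$
\end{lem}

\begin{proof}
For such $j$, we have $\un_{S_j}-\un_{S_j}\un_{D_l}=\un_{S_{b_0}}-\sum_{0\le k\le l}\un_{D_k}$. The constant family $\un_{S_{b_0}}$ is elementary. For $0\le p\le\log_2L$, put $q=\lfloor2^{-p}(l+1)\rfloor$, and let $J_p(l)=[2^p(q-1),2^pq)$ if $q$ is odd and $J_p(l)=\emptyset$ otherwise. The $J_p(l)$ partition $[0,l]$. For fixed $p$, the set $J_p(l)$ depends only on $q$, and different values of $q$ give disjoint sets. As the $D_k$ are disjoint, the family $-\sum_{k\in J_p(l)}\un_{D_k}$ is elementary.
\end{proof}

\section{A transference theorem}

In this section we show that, on all but a few scales, $K$ frequencies cost no more than one. We first define the good scales and count the others.

\subsection{Stable intervals}

Let $\T^\La=(\R/\Z)^\La$, with normalized Haar measure $|\cdot|$, and define a homomorphism
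$$\chi:\R^d\to\T^\La,\qquad \chi(s)=(\la\cdot s)_{\la\in\La}.$$
Let $\kappa=\lceil\log_2K\rceil$, and let $V$ be the image of the cube $[-2^{-\kappa-1},2^{-\kappa-1}]^\La$ in $\T^\La$. For $1\le i\le m$ and $j\in\Z$ set
$$A^i_j=V+\{\chi(u):u\in\R^{d_i},\ |u|\le2^j\}.$$
These compact sets increase with $j$, and $2^{-\kappa K}\le|V|\le|A^i_j|\le1$.

\begin{defi}
A nonempty interval $[b,c)$ is \emph{$i$-stable} if $|A^i_c|\le2|A^i_{b-\kappa}|$.
\end{defi}

\begin{lem}\label{count}
For each $i$, every finite interval can be partitioned into at most $2\kappa(\kappa+1)K+1$ intervals, each of which is $i$-stable or a singleton.
\end{lem}

\begin{proof}
The function $\nu(j)=\lfloor\log_2|A^i_j|\rfloor$ is nondecreasing and takes integer values in $[-\kappa K,0]$. Hence
$$\sum_{j\in\Z}\big(\nu(j+1)-\nu(j-\kappa)\big)\le(\kappa+1)\kappa K.$$
So at most $(\kappa+1)\kappa K$ integers $j$ satisfy $\nu(j+1)\ne\nu(j-\kappa)$. Take these as singletons. If $[b,c)$ contains none of them, then $\nu$ is constant on each of the overlapping intervals $[j-\kappa,j+1]$, $b\le j<c$. Thus $\nu(c)=\nu(b-\kappa)$, and $[b,c)$ is $i$-stable.
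\end{proof}

\subsection{The maximal inequality on a stable block}

The following is the main result of the section. Its constant does not depend on $K$ or on the lengths of the intervals.

\begin{thm}\label{block}
Let $\La$ be separated and $\emptyset\ne I\subset\{1,\dots,m\}$. Let $B=\prod_{i\in I}[b_i,c_i)$, where $[b_i,c_i)$ is $i$-stable. Let $f=\sum_{\la\in\La}e_\la f_\la$, where $f_\la\in L_2(\N)$ and $\wh{f_\la}$ is supported in
$$\{\eta\in Q_0:|\eta_i|\le2^{-b_i}\text{ for } i\in I\}.$$
Then
$$\Big\|\Sup_{n\in B}\sum_{\la\in\La}e_\la\,(\gamma_n*f_\la)\Big\|_2\les\|f\|_2 .$$
\end{thm}

\begin{proof}
The $f_\la$ are continuous, since their spectra are compact. For $s\in\R^d$ and $z\in\T^\La$ define
$$F(s,z)=\sum_\la e(z_\la)f_\la(s),\qquad
\Phi(s,z)=\Big\|\Sup_{n\in B}\sum_\la e(z_\la)(\gamma_n*f_\la)(s)\Big\|_{L_2(\M)} .$$
The functions $e_\la f_\la(\cdot+t)$ have disjoint spectra. So for all $t\in\R^d$ and $w\in\T^\La$,
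\begin{equation}\label{orth}
 \int_{\R^d}\big\|F(s+t,\chi(s)+w)\big\|_2^2\,ds=\sum_\la\|f_\la\|_2^2=\|f\|_2^2 .
\end{equation}
Let $N(w)^2=\int_{\R^d}\Phi(s,\chi(s)+w)^2ds$. By Lemma~\ref{norm}(iii), $N(w)$ is the left-hand side of the theorem with $f$ replaced by $\pi_wf=\sum_\la e(w_\la)e_\la f_\la$. Our goal is to bound $N(0)$. A change of variables gives
\begin{equation}\label{shift}
 N(w)^2=\int_{\R^d}\Phi\big(s+t,\chi(s)+\chi(t)+w\big)^2ds,\qquad t\in\R^d.
\end{equation}
We proceed in three steps.

\smallskip\noindent{\it Step~1.} We claim that
\begin{equation}\label{near}
 N(0)\le N(w)+C\|f\|_2\quad\text{ for all }\ w\in\sum_{i\in I}A^i_{b_i-\kappa},
\end{equation}
where $C\les1$. Write $w=\chi(u)+v$, where $u\in\R^I$, $|u_i|\le2^{b_i-\kappa}$, and $v$ has a representative with $|v_\la|\le m2^{-\kappa-1}$. Put $h_\la=f_\la(\cdot+u)-e(v_\la)f_\la$. On the spectrum of $f_\la$ we have $|e(\eta\cdot u)-e(v_\la)|\le3\pi m2^{-\kappa}$, so $\|h_\la\|_2\les K^{-1}\|f_\la\|_2$. By the triangle inequality,
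$$\Phi\big(s+u,\chi(s)+\chi(u)\big)\le\Phi\big(s,\chi(s)+w\big)+\sum_\la\big\|\Sup_{n\in B}(\gamma_n*h_\la)(s)\big\|_{L_2(\M)} .$$
Take the $L_2$-norm in $s$. By \eqref{shift} the left-hand side gives $N(0)$. By Lemma~\ref{HL} the last sum contributes at most a constant times $K^{-1}\sum_\la\|f_\la\|_2\le\|f\|_2$. This proves \eqref{near}.

\smallskip\noindent{\it Step~2.} We now use stability. Let $\mu$ be the convolution of the uniform probability measures on the sets $A^i_{b_i-\kappa}$, $i\in I$. Define $\mu'$ in the same way from the sets $A^i_{c_i}$. Let
$$W=\{t\in\R^I:|t_i|\le2^{c_i-1}\text{ for } i\in I\}.$$
If $t\in W$, then $\chi(t_i)+A^i_{b_i-\kappa}\subset A^i_{c_i}$, because $2^{c_i-1}+2^{b_i-\kappa}\le2^{c_i}$. By stability, the uniform probability on the smaller set is at most twice the uniform probability on the larger one. Hence the translate of $\mu$ by $\chi(t)$ is at most $2^m\mu'$. We insert this in \eqref{shift} and average over $t\in W$:
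\begin{equation}\label{avg}
 \int N(w)^2d\mu(w)\le\frac{2^m}{|W|}\int\!\!\int_{\R^d}\int_W\Phi\big(s+t,\chi(s)+w\big)^2\,dt\,ds\,d\mu'(w).
\end{equation}

\smallskip\noindent{\it Step~3.} In the inner integral of \eqref{avg}, the point $z=\chi(s)+w$ does not depend on $t$. So we are dealing with ordinary averages of the single function $t\mapsto F(s+t,z)$. For $n\in B$ the measure $\gamma_n$ is supported in $W$. Applying Lemma~\ref{HL} to $t\mapsto\un_{2W}(t)F(s+t,z)$ on $\R^I$, we get
$$\int_W\Phi(s+t,z)^2dt\les\int_{2W}\|F(s+t,z)\|_2^2\,dt .$$
Substitute this in \eqref{avg} and integrate first in $s$, using \eqref{orth}. Since $|2W|\le2^d|W|$, we obtain $\int N(w)^2d\mu(w)\les\|f\|_2^2$. The measure $\mu$ is carried by the set in \eqref{near}, so $N(0)\les\|f\|_2$.
\end{proof}

\section{Maximal inequalities}

We now put the stable blocks together. We treat separated frequencies first, and then remove the separation in the one-parameter case.

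\subsection{Separated frequencies}

\begin{thm}\label{several}
Let $\La\subset\R^d$ be a separated set of at most $K$ points. Then
$$\big\|\Sup_{n\in\mathbb N_0^m}M_{R_n}f\big\|_2\les(\log K)^m\|f\|_2,\qquad f\in L_2(\N).$$
\end{thm}

\begin{proof}
We may restrict $n$ to $[0,J)^m$ for some $J$, and assume that $\wh f$ is supported in $R_0$. All symbols are then considered on $R_0$ only. Each $\xi\in R_0$ can be uniquely written as $\xi=\la+\eta(\xi)$ with $\la\in\La$ and $\eta(\xi)\in Q_0$. For $j\ge0$ let
$$S^i_j=\{\xi\in R_0:|\eta_i(\xi)|\le2^{-j}\},\qquad\text{so that}\qquad\un_{R_n}=\prod_{i=1}^m\un_{S^i_{n_i}} .$$

Fix $i$. Partition $[0,J)$ as in Lemma~\ref{count}, and let $D^i_l$ be the sets associated in Lemma~\ref{RM} to this partition and to $(S^i_j)_j$. For $j$ in the $l$th interval put
$$\rho^i_j(\xi)=\wh{\gamma^i_j}(\eta(\xi))\,\un_{D^i_l}(\xi)$$
if this interval is $i$-stable, and $\rho^i_j=0$ otherwise. The family $\un_{S^i_j}\un_{D^i_l}-\rho^i_j$ has a bounded square sum in $j$. Indeed, the stable intervals are controlled by \eqref{square}; the other intervals are singletons, and the $D^i_l$ are disjoint. So this family is elementary, for the partition into singletons. By Lemmas~\ref{RM} and \ref{count}, $(\un_{S^i_j})_j$ is therefore the sum of $(\rho^i_j)_j$ and $O(\log K)$ elementary families.

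Multiplying these decompositions, we write $\un_{R_n}$ as a sum of $O((\log K)^m)$ families
$$\phi_n=\prod_{i\in I}\rho^i_{n_i}\prod_{i\notin I}\sigma^i_{n_i},$$
where $I\subset\{1,\dots,m\}$ and each $\sigma^i$ is elementary. It remains to show that $\|\sup^+_nM_{\phi_n}f\|_2\les\|f\|_2$ for each of them.

Partition $[0,J)^m$ into boxes $E_\beta=\prod_iE^i_{\beta_i}$. For $i\in I$ we use the intervals of Lemma~\ref{count}, and for $i\notin I$ those in the definition of the elementary family $\sigma^i$. Put
$$\psi_\beta=\prod_{i\in I}\un_{D^i_{\beta_i}}\prod_{i\notin I}\sigma^i_{(\beta_i)},\qquad f^\beta=M_{\psi_\beta}f=\sum_\la e_\la f^\beta_\la,$$
where $f^\beta_\la$ has spectrum in $Q_0$. Then $\sum_\beta|\psi_\beta|^2\les1$. If $E^i_{\beta_i}$ is not $i$-stable for some $i\in I$, then $\phi_n=0$ on $E_\beta$. Otherwise, for $n\in E_\beta$,
$$M_{\phi_n}f=\sum_\la e_\la\big(\gamma_{(n_i)_{i\in I}}*f^\beta_\la\big).$$
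If $i\in I$ and $E^i_{\beta_i}=[b_i,c_i)$, then $D^i_{\beta_i}\subset S^i_{b_i}$. So $f^\beta$ satisfies the spectral assumption of Theorem~\ref{block}. That theorem, or Lemma~\ref{norm}(i) if $I=\emptyset$, bounds the maximal norm over $E_\beta$ by a constant times $\|f^\beta\|_2$. By Lemma~\ref{norm}(ii),
$$\big\|\Sup_nM_{\phi_n}f\big\|_2^2\les\sum_\beta\|f^\beta\|_2^2\les\|f\|_2^2 .\qedhere$$
\end{proof}

\subsection{Arbitrary frequencies}

\begin{thm}\label{one}
Let $\La\subset\R^d$ be any set of at most $K$ points, and $R_j=\{\xi:\operatorname{dist}(\xi,\La)\le2^{-j}\}$. Then
$$\big\|\Sup_{j\in\Z}M_{R_j}f\big\|_2\les\log K\,\|f\|_2,\qquad f\in L_2(\N).$$
\end{thm}

\begin{proof}
Call $j$ critical if $2^{-j-2}\le|\la-\la'|\le2^{-j+2}$ for some $\la,\la'\in\La$. There are at most $5K^2/2$ critical integers. So any finite interval splits into at most $5K^2+1$ intervals, each of which is a singleton or contains no critical integer. We claim that for each such interval $[b,c)$ and every $g\in L_2(\N)$,
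\begin{equation}\label{run}
 \big\|\Sup_{b\le j<c}M_{R_j}g\big\|_2\les\log K\,\|g\|_2 .
\end{equation}

This is trivial for a singleton. In the other case, no distance between points of $\La$ lies in $[2^{-c-1},2^{-b+2}]$. Let $\La'$ be a maximal subset of $\La$ with mutual distances greater than $2^{-b+2}$, and let $R'_j$ be its neighborhoods. Every point of $\La$ is within $2^{-c-1}$ of $\La'$. Hence $R'_j\subset R_j\subset R'_{j-1}$ for $b\le j<c$. The sets $R_j\setminus R'_j$ are thus disjoint, and their indicators form an elementary family. On the other hand, $2^b\La'$ is separated. After a dilation, Theorem~\ref{several} with $m=1$ applies to $(R'_j)_{j\ge b}$. Together with \eqref{elem}, this gives \eqref{run}.

Now apply Lemma~\ref{RM} with $S_j=R_j$. The elementary families contribute $O(\log K)\|f\|_2$, by \eqref{elem}. By Lemma~\ref{norm}(ii) and \eqref{run}, the remaining term contributes at most a constant times
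$$\log K\,\Big(\sum_l\|M_{D_l}f\|_2^2\Big)^{1/2}\le\log K\,\|f\|_2 .\qedhere$$
\end{proof}

\begin{rk}
Let $\M=\C$, $m=1$ and $r>2$. Replace the supremum over $j$ by the supremum plus the $r$-variation in $j$. Lemma~\ref{norm} then remains true, with an absolute constant in (ii) for partitions into intervals, which are the only ones used. Lemma~\ref{HL} becomes the variational inequality for averages \cite{B89, JSW}. No other property of the norm enters the proofs. So Theorem~\ref{one} holds for the $r$-variation, with constant $C_{r,d}\log K$. The variational bounds we know of, such as that of \cite{ZK}, have the factor $(\log K)^2$.
\end{rk}

\section{Optimality}

This section shows that the preceding theorems cannot be improved, even for scalar functions.

\begin{thm}\label{sharp}
For all sufficiently large $K$ there are a separated set $\La\subset\R^d$ of at most $K$ points and a nonzero $f\in L_2(\R^d)$ such that
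$$\Big\|\sup_{n\in\mathbb N_0^m}|M_{R_n}f|\Big\|_2\gtrsim(\log K)^m\|f\|_2 .$$
\end{thm}

We require a discrete form of the example of \cite{Ki, Ka}, and include its short proof.

\begin{lem}\label{sector}
For $0\le\theta\le1$ define a polynomial on $\T^2$ by
$$p_\theta(x,y)=\sum_{r=1}^N\frac1r\sum_{0\le k\le\theta r}e(rx+ky).$$
If $N$ is large, then $\big\|\sup_\theta|p_\theta|\big\|_2\gtrsim\log N\,\|p_1\|_2$.
\end{lem}

\begin{proof}
Clearly $\|p_1\|_2^2\les\log N$. Summing in $k$, we get
$$(e(y)-1)\,p_\theta(x,y)=\sum_{r=1}^N\frac1r\,e\big(rx+(\lfloor\theta r\rfloor+1)y\big)-\sum_{r=1}^N\frac{e(rx)}r .$$
Let $N^{-1/2}\le y\le\frac18$ and $-y\le x\le-y/2$, and take $\theta=-x/y$. Then $rx+(\lfloor\theta r\rfloor+1)y\in(0,y]$, so the real part of the first sum is at least $2^{-1/2}\log N$. Split the second sum at $r=1/|x|$ and sum by parts beyond this point. This bounds it by $\log(1/|x|)+2\le\frac12\log N+3$. Thus $|p_\theta(x,y)|\gtrsim y^{-1}\log N$ for large $N$. Integrating the square over the above region gives $\|\sup_\theta|p_\theta|\|_2^2\gtrsim(\log N)^3$.
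\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
First let $m=d=1$. For $0\le k\le r$ and $1\le r\le N$ put $\omega_{r,k}=A(r+k\sqrt2)$, where $A$ is so large that these points are more than $4$ apart. List the distinct values of $k/r$ as $\theta_0>\theta_1>\cdots$, and let
$$\la_{r,k}=\omega_{r,k}+\tfrac34\,2^{-l}\quad\text{ if }\ k/r=\theta_l .$$
These points form a separated set $\La$ of at most $2N^2$ elements. The point $\omega_{r,k}$ is interior to $R_j$ if $k/r\le\theta_j$, and exterior to it otherwise.

Let $h\ne0$ be a Schwartz function whose Fourier transform has compact support, and $f(s)=h(\delta s)\,p_1(As,A\sqrt2s)$. For small $\delta>0$,
$$M_{R_j}f(s)=h(\delta s)\,p_{\theta_j}(As,A\sqrt2s),$$
and every $p_\theta$ is one of the $p_{\theta_j}$. For any continuous function $\Psi$ on $\T^2$,
$$\lim_{\delta\to0}\,\delta\int_\R|h(\delta s)|^2\,\Psi(As,A\sqrt2s)\,ds=\|h\|_2^2\int_{\T^2}\Psi ;$$
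it suffices to check this on characters. Apply it to $\sup_\theta|p_\theta|^2$ and to $|p_1|^2$. Lemma~\ref{sector} then gives the lower bound $\log N$.

For $m=1$ and $d>1$, place the frequencies on the first axis and take $h$ on $\R^d$. For general $m$, take the product of $m$ such sets and the tensor product of the corresponding functions. The maximal function factorizes, which gives the lower bound $(\log N)^m$ with at most $(2N^2)^m$ frequencies.
\end{proof}

\begin{rk}\label{unsep}
Separation cannot be dropped from Theorem~\ref{several}. Let $m=d=2$ and $L=100N$. For $0\le l\le L$ put $Z_l=\{1\le a\le N:\cos(2\pi al/L)>0\}$, and let
$$\La=\big\{(4a,0)+\tfrac34(2^{-l},2^{l-L}):0\le l\le L,\ a\in Z_l\big\}.$$
Then $(4a,0)$ is interior to $R_{(l,L-l)}$ if $a\in Z_l$, and exterior to it otherwise. Choosing $l/L$ nearest to $y\in[0,1]$, we have
$$\max_l\Big|\sum_{a\in Z_l}e(ay)\Big|\ge\sum_{a=1}^N\max(\cos2\pi ay,0)-\frac{2\pi N^2}L .$$
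The mean of the right-hand side is at least $N/4$. Test the maximal operator on $h(\delta s)\sum_{a=1}^Ne(4as_1)$ as above. Its norm is at least $\sqrt N/4$, while $|\La|\les N^2$.
\end{rk}

\section{The link with flows and quantum tori}\label{link}

The inequalities on $\R^d$ pass to other settings by standard transference arguments. Let $\alpha$ be a w*-continuous action of $\R^d$ on $\M$ by trace preserving automorphisms. Write $\alpha_s=\int e(s\cdot\xi)\,dP(\xi)$ on $L_2(\M)$, where $P$ is a spectral measure.

\begin{prop}\label{flow}
Theorems~\ref{several} and \ref{one} remain true with $M_{R_n}f$ replaced by $P(R_n)x$ and $\|f\|_2$ by $\|x\|_2$, for $x\in L_2(\M)$.
\end{prop}

\begin{proof}
Fix finitely many indices $n$, and let $\mu_x=\|P(\cdot)x\|_2^2$. By dilation, the theorems apply to the sets $R^\rho_n=\La+\rho Q_n$ for $\rho>1$ close to $1$. For all but countably many $\rho$, the boundaries of these sets are $\mu_x$-null. Fix such a $\rho$ and a Schwartz function $h$ with $\|h\|_2=1$. For $y\in L_2(\M)$ put $y^\delta(s)=\delta^{d/2}h(\delta s)\alpha_s(y)$. If $R=R^\rho_n$, then by the Plancherel formula,
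$$\big\|M_R\,x^\delta-(P(R)x)^\delta\big\|_2^2=\iint\big|\un_R(\xi+\delta\eta)-\un_R(\xi)\big|^2|\wh h(\eta)|^2\,d\eta\,d\mu_x(\xi).$$
This tends to $0$ with $\delta$. Each $\alpha_s$ preserves the maximal norm. So by Lemma~\ref{norm}(iii), the families $((P(R^\rho_n)x)^\delta)_n$ and $(P(R^\rho_n)x)_n$ have the same maximal norm; also $\|x^\delta\|_2=\|x\|_2$. We apply the theorems to $x^\delta$, let $\delta\to0$, and then let $\rho$ decrease to $1$.
\end{proof}

Let $\T^d_\theta$ be the quantum torus of \cite{CXY, XXY}, with its Fourier basis $(U^k)_{k\in\Z^d}$. Taking $\alpha_s(U^k)=e(s\cdot k)U^k$, we obtain the following.

\begin{cor}
Let $\La\subset\R^d$ have at most $K$ points. Then, uniformly in $\theta$,
$$\Big\|\Sup_{j\in\Z}\sum_{k\in\Z^d,\ \operatorname{dist}(k,\La)\le2^{-j}}\wh x(k)U^k\Big\|_2\les\log K\,\|x\|_2,\qquad x\in L_2(\T^d_\theta).$$
The analogue of Theorem~\ref{several} holds on $\T^d_\theta$ too.
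\end{cor}

The form needed for discrete ergodic averages is the following one.

\begin{prop}
Let $\La\subset\R^d/\Z^d$ have at most $K$ points, and let $R_j$ be its closed neighborhood of radius $2^{-j}$. Then
$$\big\|\Sup_{j\in\Z}M_{R_j}f\big\|_2\les\log K\,\|f\|_2,\qquad f\in\ell_2(\Z^d;L_2(\M)).$$
\end{prop}

\begin{proof}
Lift $\La$ to $Q=[-\frac12,\frac12]^d$ and add its translates by $\{-1,0,1\}^d$. The neighborhoods $R'_j$ of the resulting set of at most $3^dK$ points agree with $R_j$ on $Q$. Extend $f$ to the function $g$ on $\R^d$ with $\wh g=\un_Q\wh f$. Then $\|g\|_2=\|f\|_2$, and $g_j=M_{R'_j}g$ restricts to $M_{R_j}f$ on $\Z^d$. Let $\varphi$ be a Schwartz function with $\wh\varphi=1$ on $Q$. Since $g_j=\varphi*g_j$, for $k\in\Z^d$ we have
$$\big\|\Sup_jg_j(k)\big\|_2^2\le\|\varphi\|_1\int_{\R^d}|\varphi(k-s)|\,\big\|\Sup_jg_j(s)\big\|_2^2\,ds .$$
Sum over $k$ and apply Theorem~\ref{one}.
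\end{proof}

Our argument uses orthogonality in \eqref{orth} and in the assembly of the blocks, so it is confined to $L_2$. We leave the following question open.

\begin{problem}
For $1<p<\infty$ and $p\ne2$, what is the exact order in $K$ of the best constant in the $L_p(\N)$-analogue of Theorem~\ref{one}?
\end{problem}

\begin{thebibliography}{99}

\bibitem{B89} J. Bourgain. Pointwise ergodic theorems for arithmetic sets. \emph{Publ. Math. IH\'ES} 69 (1989), 5--45.

\bibitem{B99} J. Bourgain. On triples in arithmetic progression. \emph{Geom. Funct. Anal.} 9 (1999), 968--984.

\bibitem{BKO} J. Bourgain, S. Kostyukovsky and A. Olevskii. A remark on a maximal operator for Fourier multipliers. \emph{Real Anal. Exchange} 26 (2000/01), 901--904.

\bibitem{Ca} A. P. Calder\'on. Ergodic theory and translation-invariant operators. \emph{Proc. Nat. Acad. Sci. USA} 59 (1968), 349--353.

\bibitem{CXY} Z. Chen, Q. Xu and Z. Yin. Harmonic analysis on quantum tori. \emph{Comm. Math. Phys.} 322 (2013), 755--805.

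\bibitem{DJ} A. Defant and M. Junge. Maximal theorems of Menchoff--Rademacher type in non-commutative $L_q$-spaces. \emph{J. Funct. Anal.} 206 (2004), 322--355.

\bibitem{DTT} C. Demeter, T. Tao and C. Thiele. Maximal multilinear operators. \emph{Trans. Amer. Math. Soc.} 360 (2008), 4989--5042.

\bibitem{HLRW} G. Hong, W. Li, E. Ricard and L. Wang. Noncommutative maximal inequalities for polynomial ergodic averages. arXiv:2610.06455.

\bibitem{HWW} G. Hong, S. Wang and X. Wang. Pointwise convergence of noncommutative Fourier series. arXiv:1908.00240.

\bibitem{JSW} R. L. Jones, A. Seeger and J. Wright. Strong variational and jump inequalities in harmonic analysis. \emph{Trans. Amer. Math. Soc.} 360 (2008), 6711--6742.

\bibitem{Ju} M. Junge. Doob's inequality for non-commutative martingales. \emph{J. Reine Angew. Math.} 549 (2002), 149--190.

\bibitem{JX} M. Junge and Q. Xu. Noncommutative maximal ergodic theorems. \emph{J. Amer. Math. Soc.} 20 (2007), 385--439.

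\bibitem{Ka} G. A. Karagulyan. A sharp estimate for the majorant norm of a rearranged trigonometric system. \emph{Russian Math. Surveys} 75 (2020), 569--571.

\bibitem{Ki} J. Kim. Sharp $L^2$ bound of maximal Hilbert transforms over arbitrary sets of directions. \emph{J. Math. Anal. Appl.} 335 (2007), 56--63.

\bibitem{KMT} B. Krause, M. Mirek and B. Trojan. Two-parameter version of Bourgain's inequality: rational frequencies. \emph{Adv. Math.} 323 (2018), 720--744.

\bibitem{La} M. T. Lacey. The bilinear maximal functions map into $L^p$ for $2/3<p\le1$. \emph{Ann. of Math.} 151 (2000), 35--57.

\bibitem{Mei} T. Mei. Operator valued Hardy spaces. \emph{Mem. Amer. Math. Soc.} 188 (2007), no. 881.

\bibitem{MT} M. Mirek and B. Trojan. Discrete maximal functions in higher dimensions and applications to ergodic theory. \emph{Amer. J. Math.} 138 (2016), 1495--1532.

\bibitem{NOT} F. Nazarov, R. Oberlin and C. Thiele. A Calder\'on--Zygmund decomposition for multiple frequencies and an application to an extension of a lemma of Bourgain. \emph{Math. Res. Lett.} 17 (2010), 529--545.

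\bibitem{Pi} G. Pisier. Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps. \emph{Ast\'erisque} 247 (1998).

\bibitem{XXY} X. Xiong, Q. Xu and Z. Yin. Sobolev, Besov and Triebel--Lizorkin spaces on quantum tori. \emph{Mem. Amer. Math. Soc.} 252 (2018), no. 1203.

\bibitem{ZK} P. Zorin-Kranich. Variation estimates for averages along primes and polynomials. \emph{J. Funct. Anal.} 268 (2015), 210--238.

\end{thebibliography}

\end{document}
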